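\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Disc}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\title{The Sharp Total Mean Curvature Gap for\\ Immersed Scalar-Flat Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E_n$ be the value of $\int|H|^n$ on the rotational scalar-flat hypersurfaces with two ends in $\R^{n+1}$, $n\ge3$. We prove that a complete immersed scalar-flat hypersurface with $\int|H|^n\le2E_n$ is a hyperplane or one of these rotational hypersurfaces. This gives the optimal constant in a gap theorem of Zhou, its equality case, and a second gap above it. We also construct examples of finite energy in $\R^4$ with any number $k\ge3$ of ends.
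\end{abstract}

\section{Introduction}

A gap theorem asserts that a complete submanifold with little curvature has none. One then wants to know the least curvature a nontrivial example can have, and which examples attain it. We answer both questions for scalar-flat hypersurfaces of Euclidean space.

Let $F:M^n\to\R^{n+1}$, $n\ge3$, be a smooth immersion of a connected manifold without boundary. Write $A$ for its shape operator and $H=\frac1n\tr A$. By the Gauss equation, the induced metric $g$ is scalar-flat exactly when $|A|=n|H|$. We call the scale-invariant integral $\int_M|H|^n$ the \emph{energy}. The basic examples are the \emph{Schwarzschild hypersurfaces}. Up to a rigid motion, they are obtained by rotating a unit-speed curve $(\varrho(s),z(s))$, $s\in\R$, with $\varrho$ strictly convex and $z'=(a/\varrho)^{(n-2)/2}$, $a>0$. Their energy, computed in \cite{Zhou}, is
\[
E_n=\frac{2^{1-n}}{n-2}\,|\Sph^n|.
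\]

Li--Xu--Zhou \cite{LXZ} and Bai--Luo \cite{BL} obtained rigidity at small energy under auxiliary hypotheses. Zhou \cite[Theorem~1.1]{Zhou} removed these: a complete scalar-flat immersion with $\|H\|_{L^n}<\beta_n$ is a hyperplane, where $\beta_n$ is a small constant derived from the Michael--Simon inequality. He asked whether the Schwarzschild hypersurfaces have the least energy among nonflat examples.

The analogous question for minimal submanifolds was settled in \cite{ZhouMin}, using Morse theory and theorems of Anderson \cite{Anderson} and Schoen \cite{Schoen}. For arbitrary complete immersions with $A\in L^n$, Zhou \cite{ZhouTop} proved properness and sharp topological bounds; see also Zhang \cite{Zhang}. For a scalar-flat hypersurface with $k$ ends, these bounds give energy at least $n^{-n/2}|\Sph^n|(k-1)$. The coefficient is smaller than $E_n$ unless $n=4$, and topological bounds give nothing when $M$ is diffeomorphic to $\R^n$. Hounie--Leite \cite{HL} proved that a two-ended scalar-flat hypersurface is rotational if it is embedded, elliptic and regular at infinity. Other results under assumptions at infinity are due to do Carmo--Elbert \cite{dCE} and Huang--Wu \cite{HW}.

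Our main result answers Zhou's question in every dimension, and continues the classification up to twice the least energy.

\begin{theorem}[The sharp gap and a second gap]\label{thm:main}
Let $n\ge3$ and let $F:M^n\to\R^{n+1}$ be a complete scalar-flat immersion with
\[
\int_M|H|^n\le2E_n .
\]
Then $F$ is an embedding onto a hyperplane or a Schwarzschild hypersurface. In particular, $\|H\|_{L^n}<E_n^{1/n}$ forces a hyperplane, and this constant is optimal.
\end{theorem}

We deduce it from a description of all immersions of finite energy. For $y\in\R^n\setminus\{0\}$ put $\hat y=y/|y|$.

\begin{theorem}[Finite energy]\label{thm:finite}
Let $n\ge3$ and let $F:M^n\to\R^{n+1}$ be a complete scalar-flat immersion of finite energy. Then $M$ has a finite number $k$ of ends, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item After a rigid motion, each end is the graph of a function $u$ outside a ball in $\R^n$. Either $u$ is constant, or for some $\alpha>0$,
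\begin{equation}\label{eq:asymp}
Du=\alpha|y|^{1-n/2}\bigl(\hat y+o(1)\bigr),\qquad
D^2u=\alpha|y|^{-n/2}\Bigl(I-\frac n2\hat y\otimes\hat y+o(1)\Bigr).
\end{equation}
\item Unless $F$ is an embedding onto a hyperplane, at least two ends satisfy \eqref{eq:asymp}.
\item With $b_1=\dim H_1(M;\mathbb Z_2)$, we have $\int_M|H|^n\ge(k-1+b_1)E_n$. Equality holds only for hyperplanes and Schwarzschild hypersurfaces.
\item If $k=2$ and $M$ is orientable, then $F$ is an embedding onto a Schwarzschild hypersurface.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither theorem assumes embeddedness, ellipticity, a sign for $H$, or pointwise decay. Example~\ref{ex:noids} shows that finiteness of the energy alone does not give the conclusion of Theorem~\ref{thm:main}. We do not know whether the second threshold $2E_n$ is optimal.
\end{remark}

\noindent\emph{Strategy of the proof.}
The scalar curvature equation degenerates where $A$ has rank at most one, so the regularity theory used for minimal ends is unavailable. A maximum principle for the Gauss map first shows that the ends are graphs. Changing the sign of $A$ where $H<0$ reduces their study to the case $H\ge0$. A two-point maximum principle then gives the sharp decay of the slope, and a monotonicity formula identifies the blow-down. Each nonplanar end carries a nonzero flux, which proves (ii). Part (iii) follows from the Morse-theoretic count of \cite{ZhouMin} and a determinant inequality adapted to scalar flatness. For (iv), we show that $M$ bounds an immersed solid and apply Alexandrov reflection inside it.

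Section~\ref{sec:prelim} collects the pointwise tools. Sections~\ref{sec:ends}--\ref{sec:two} prove the theorems. Section~\ref{sec:example} contains the examples, and Section~\ref{sec:questions} lists what remains open.

\section{Scalar-flat identities and maximum principles}\label{sec:prelim}

Let $X=(y,h)\in\R^n\times\R$ be the position vector and $r=|X|$. Let $\nu$ be a local unit normal, with $A=-d\nu$. Put $S=|A|$ and $U=\{S>0\}$. On $U$, the tensor $N=A/\tr A$ is independent of the choice of $\nu$ and satisfies
\begin{equation}\label{eq:N}
\tr N=|N|=1.
\end{equation}
Off $U$, let $N$ be any symmetric tensor satisfying \eqref{eq:N}. Define
\[
B=g-N,\qquad P=SB,\qquad T=ABA,\qquad \cL f=\ip{B}{\nabla^2f}.
\]
We use $\cL$ only pointwise, so $B$ need not be continuous.

An isometric immersion of a smooth scalar-flat manifold is called \emph{almost smooth} if it is $C^{2,1}$ and is smooth on $U$. The next two subsections apply to such immersions.

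\subsection{The Newton tensor}

\begin{lemma}\label{lem:algebra}
We have $\tr B=n-1$ and $\ip BA=0$. For symmetric $Z$,
\begin{equation}\label{eq:dual}
\tr Z\ge|Z|\quad\Longrightarrow\quad\ip BZ\ge0 .
\end{equation}
For each unit tangent vector $\tau$,
\begin{equation}\label{eq:squares}
B(\tau,\tau)=\tfrac12|N-\tau\otimes\tau|^2
=\tfrac{2(n-1)}n-\tfrac12\bigl|N-\tfrac2ng+\tau\otimes\tau\bigr|^2 .
\end{equation}
Thus $0\le B\le\frac{2(n-1)}ng$, and $B>0$ where $\operatorname{rank}A\ge2$. Finally,
\begin{equation}\label{eq:T}
0\le T\le\frac{n-2}n(\tr T)\,g .
\end{equation}
\end{lemma}

\begin{proof}
Everything except \eqref{eq:T} follows from \eqref{eq:N}, by Cauchy--Schwarz or by expanding the squares. For \eqref{eq:T}, assume $A=N$, with eigenvalues $\lambda_i$ and elementary symmetric functions $\sigma_j$. Then $T$ has eigenvalues $T_i=\lambda_i^2(1-\lambda_i)\ge0$, and $\tr T=-3\sigma_3$.

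Fix $i$ with $T_i>0$, and let $s_j$ be the elementary symmetric functions of the other eigenvalues. Since $s_1=1-\lambda_i>0$ and $s_2=-\lambda_is_1$, Newton's inequality gives
\[
s_3\le\frac{2(n-3)}{3(n-2)}\frac{s_2^2}{s_1}=\frac{2(n-3)}{3(n-2)}T_i .
\]
Hence $\tr T=3(T_i-s_3)\ge\frac n{n-2}T_i$.
\end{proof}

For a function $f$ on $\R^{n+1}$, the identity $\ip BA=0$ gives
\begin{equation}\label{eq:ambient}
\cL(f\circ X)=\ip B{D^2f|_{TM}};\qquad\text{in particular}\quad \cL X=0,\quad\cL|X|^2=2(n-1).
\end{equation}
On $U$, choose $\nu$ with $H>0$. By Codazzi, the tangential part of $\cL\nu$ is $-\nabla(\tr A-|A|)=0$. Consequently, for either normal and any smooth $\phi$ on $\Sph^n$,
\begin{equation}\label{eq:gaussmap}
\cL(\phi\circ\nu)=\ip T{\nabla^2_{\Sph^n}\phi}\qquad\text{on }U.
\end{equation}

Codazzi also gives $\Div P=0$ on $U$. Let $U_0$ be any union of components of $U$. Since $A$ vanishes on $\partial U_0$, the tensor $1_{U_0}P$ is locally Lipschitz. Its derivative vanishes almost everywhere on its zero set. Therefore, weakly on $M$,
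\begin{equation}\label{eq:div}
\Div(1_{U_0}P\nabla f)=1_{U_0}S\,\cL f .
\end{equation}

\subsection{The Gauss map}

\begin{lemma}\label{lem:max}
Let $\Omega$ be a relatively compact open set such that $\nu(\overline\Omega)$ lies in an open hemisphere. If $\ip T{\nabla^2_{\Sph^n}\phi}\ge0$ on $\Omega$, then $\phi\circ\nu$ attains its maximum over $\overline\Omega$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector orthogonal to the center of the hemisphere. For large $K$, the function $f=|X|^2+K\ip Xv$ has no critical point in $\overline\Omega$. At an interior maximum of $\phi\circ\nu+\eps f$ we therefore have $d\nu\ne0$. That point lies in $U$, where $\cL(\phi\circ\nu+\eps f)>0$, a contradiction. Let $\eps\downarrow0$.
\end{proof}

The lemma applies to $\phi=-\ip\cdot e$ on the hemisphere centered at $e$. It also applies to
\begin{equation}\label{eq:saddle}
\phi(\nu)=n(\nu_2^2+\dots+\nu_n^2)-\nu_1^2
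\end{equation}
on a fixed small cap about $e_{n+1}$, because \eqref{eq:T} gives $\ip T{\nabla^2\phi}\ge2\tr T$ at the center.

Consider a scalar-flat graph of slope at most $1/10$ over a disc $\Disc_{2s}\subset\R^n$ of radius $2s$. Then
\begin{equation}\label{eq:osc}
\osc_{\Disc_s}\nu\le C(n)\|A\|_{L^n(\Disc_{2s})}.
\end{equation}
Indeed, $\int_{\partial\Disc_{s'}}|A|^n\le Cs^{-1}\int_{\Disc_{2s}}|A|^n$ for some $s'\in(s,2s)$. Morrey's inequality on this $(n-1)$-sphere bounds the oscillation of $\nu$ there. Lemma~\ref{lem:max}, with $e$ a boundary value of $\nu$, extends the bound to $\Disc_{s'}$.

\subsection{Continuation of a rotational piece}

\begin{lemma}\label{lem:continuation}
Suppose that a complete smooth scalar-flat immersion contains an open piece of a rotation hypersurface with $\det A\neq0$. Then it is an embedding onto a Schwarzschild hypersurface.
\end{lemma}

\begin{proof}
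The profile satisfies $2\varrho\varrho''=(n-2)(1-\varrho'^2)$ and $\varrho'^2<1$. Thus $\varrho^{n-2}(1-\varrho'^2)$ is a positive constant, and the piece lies in a Schwarzschild hypersurface $\mathcal S$. Consider the open set of points having a neighborhood mapped into $\mathcal S$. At a limit point of this set, $\det A\ne0$. The equation is elliptic nearby, so the hypersurface is real analytic there. Hence the set is also closed. By completeness $F:M\to\mathcal S$ is a covering, and $\mathcal S$ is simply connected.
\end{proof}

\section{Asymptotics of ends of finite energy}\label{sec:ends}

\subsection{Graphical ends}

For smooth complete immersions with $A\in L^n$, properness and the spherical topology of the ends are proved in \cite{ZhouTop}. We also need a limiting normal, and we must allow lower regularity and a boundary. Estimate \eqref{eq:osc} gives a direct proof along the lines of \cite{Anderson}.

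\begin{proposition}\label{prop:graph}
Let $Y$ be a complete connected scalar-flat $n$-manifold with compact, possibly empty, boundary. Suppose it has an almost smooth immersion in $\R^{n+1}$ of finite energy. Then, outside a compact set, $Y$ consists of finitely many graphs, each defined outside a ball in a hyperplane and with slope tending to zero.
\end{proposition}

\begin{proof}
Let $d$ be the distance from a nonempty compact set containing $\partial Y$. Write $\mathcal B_\rho(x)$ for intrinsic balls.

\emph{Step 1: local flatness.} Let $\rho(x)$ be the supremum of the radii $\rho\le d(x)$ such that all tangent planes on $\mathcal B_\rho(x)$ make an angle less than $1/20$ with $T_xY$. Such a ball contains a graph of slope at most $1/10$ over a disc of radius $\rho/2$.

Suppose $\rho(x)<d(x)/10$. Starting from $x'=x$, replace $x'$, whenever possible, by a point of $\mathcal B_{2\rho(x')}(x')$ where $\rho<\rho(x')/2$. The total displacement is less than $4\rho(x)$, and $\rho$ is locally bounded below, so the process stops. At the last point, $\rho\ge\rho(x')/2$ on $\mathcal B_{2\rho(x')}(x')$. Apply \eqref{eq:osc} a bounded number of times along each geodesic from $x'$. It follows that the tangent planes on this ball oscillate by at most $C\|A\|_{L^n(\{d>d(x)/3\})}$. For large $d(x)$, this contradicts the definition of $\rho(x')$.

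Thus $\rho\ge d/10$ far out. By \eqref{eq:osc}, the oscillation of the tangent plane on $\mathcal B_{d(x)/50}(x)$ tends to zero as $d(x)\to\infty$.

\emph{Step 2: cross-sections.} Take a shortest geodesic from the compact set to $x$, and scale its image by $1/d(x)$. By Step 1, every limit of these curves as $d(x)\to\infty$ is locally a unit-speed straight line. It is therefore a unit segment from the origin, and its last portion lies in the limiting tangent plane. Hence $r/d\to1$ and $\ip X\nu/r\to0$. So $r$ is proper and has no critical points far out. There are finitely many ends, each foliated by connected closed sections $\Sigma_R\subset\{r=R\}$.

Fix $x\in\Sigma_R$, and let $\pi$ be the orthogonal projection to the linear space $T_xY$. Consider the map $R\,\pi X/|\pi X|$ on the ball of radius $10R$ about $x$ in $\Sigma_R$. It is a local diffeomorphism to a round sphere of radius $R$, with distortion $1+o(1)$. Lift the meridians issuing from the image of $x$. The lifts have a common endpoint, since $\Sph^{n-2}$ is connected. They form a section with open and closed image. Thus $\Sigma_R$ is a sphere of diameter $O(R)$. The end has a global normal, and $\osc_{\Sigma_R}\nu\to0$.

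\emph{Step 3: the limiting normal.} Suppose $\nu$ has no limit on an end. Then there are a small $\delta>0$ and arbitrarily large $R<R'$ with the following property. In suitable axes, the values of $\nu$ on $\Sigma_R$ and $\Sigma_{R'}$ are
\[
-\sin\delta\,e_1+\cos\delta\,e_{n+1}+o(1)\qquad\text{and}\qquad\sin\delta\,e_1+\cos\delta\,e_{n+1}+o(1),
\]
and between these sections $\nu$ stays within $4\delta$ of $e_{n+1}$. The function \eqref{eq:saddle} is negative on both sections. It is nonnegative at an intermediate point where $\nu_1=0$. This contradicts Lemma~\ref{lem:max}.

We may therefore assume $\nu\to e_{n+1}$. Then $h=o(r)$, and the projection to $\R^n$ is a proper local diffeomorphism over the exterior of a large ball. That exterior is simply connected and we are considering a single end, so there is one sheet.
\end{proof}

\subsection{Decay of the slope}

In this subsection, $u$ defines an almost smooth scalar-flat graph of finite energy outside a ball. We assume that $Du\to0$ and that \emph{$H\ge0$ for the upward normal}. Put
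\[
\omega(t)=\sup_{|y|\ge t}|Du|=\max_{|y|=t}|Du|,
\]
where the equality follows from Lemma~\ref{lem:max}. Let $\theta$ be the angle between $\nu$ and $e_{n+1}$. Where $\theta>0$, set $\eta=\nabla h/|\nabla h|$. Then
\begin{equation}\label{eq:theta}
\nabla h=\sin\theta\,\eta,\qquad\nabla\theta=A\eta .
\end{equation}
We begin with a gradient estimate of the type introduced by Korevaar \cite{Korevaar}.

\begin{lemma}\label{lem:gradient}
If $|Du|\le1$ on $\overline{\Disc}_\rho(y_0)$, then $|Du(y_0)|\le C(n)\rho^{-1}\osc_{\Disc_\rho(y_0)}u$.
\end{lemma}

\begin{proof}
Normalize $0\le h\le m$, where $m>0$ is the oscillation. Put $\chi=1-|y-y_0|^2/\rho^2$ and $\varphi(h)=-\frac13\log(2m-h)$. At a positive maximum of $\chi\theta e^{\varphi}$,
\[
A\eta=\nabla\theta=-\theta(\varphi'\sin\theta\,\eta+\nabla\log\chi).
\]
If $\varphi'\sin\theta\le|\nabla\log\chi|$, then $\chi\theta\le Cm/\rho$. Otherwise $A(\eta,\eta)<0$, so the point lies in $U$ and $B(\eta,\eta)>1$. Distance from $e_{n+1}$ is convex on the upper hemisphere, so $\cL\theta\ge0$ by \eqref{eq:gaussmap}. Therefore
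\[
0\ge\cL\log(\chi\theta e^\varphi)\ge(\varphi''-2\varphi'^2)\sin^2\theta\,B(\eta,\eta)-\frac C{\rho^2\chi^2}.
\]
Since $\varphi''-2\varphi'^2\ge1/(36m^2)$, we again get $\chi\theta\le Cm/\rho$. The values of $e^\varphi$ differ by a factor of at most $2$, and the lemma follows.
\end{proof}

Fix a small $c=c(n)>0$. After a dilation, $u$ is defined and $\frac c2$-Lipschitz on $\{|y|\ge1/2\}$, and $|u|\le\frac c2|y|$. Define $G$ on $[1,\infty)$ by $G(1)=0$ and
\[
G'(t)=\tfrac1{10}t^{1-n/2}(2-t^{-1/4}).
\]
Then $G''<0$ and $G''+\frac{n-2}{2t}G'=\frac1{40}t^{-n/2-1/4}$. For any tensor $B=g-N$ with $N$ as in \eqref{eq:N}, Lemma~\ref{lem:algebra} gives
\begin{equation}\label{eq:G}
\ip B{D^2G(r)}=(n-1)\frac{G'}r+\Bigl(G''-\frac{G'}r\Bigr)B(\nabla r,\nabla r)\ge\frac1{40}r^{-n/2-1/4}.
\end{equation}
In the next lemma it is essential that the coefficient of $s\,\omega(R/2)$ is exactly one.

\begin{lemma}[Two-point estimate]\label{lem:two}
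Let $X_0,X_0'$ be points of the graph with $1\le|X_0|,|X_0'|\le R$. Suppose that $s=|y_0-y_0'|$ satisfies $R^{3/4}\le s\le R/8$. Then
\[
u(y_0)-u(y_0')\le s\,\omega(R/2)+2G(R)-G(|X_0|)-G(|X_0'|).
\]
\end{lemma}

\begin{proof}
Put $L=\omega(R/2)$, $z_0=y_0-y_0'$, and
\[
\Psi(z)=\frac L2\Bigl(\frac{|z|^2}s+s\Bigr)+\frac cs|z-z_0|^2 .
\]
Then $\Psi(z)\ge L|z|$, $\Psi(z_0)=Ls$, and $0\le D^2\Psi\le(3c/s)I$. Maximize the ambient function
\[
\Xi(X,X')=h-h'-\Psi(y-y')+G(r)+G(r')
\]
over pairs of points of the graph with $1\le r,r'\le R$. We must show that the maximum is at most $2G(R)$.

Suppose it is larger. At a maximizing pair, $z=y-y'$ satisfies $\Psi(z)<h-h'\le\frac c2|z|$. This implies $|z-z_0|\le s$, and hence $|z|\le R/4$ and $|D\Psi(z)|\le3c$. If $r=R$ or $r'=R$, the segment from $y$ to $y'$ lies outside $\Disc_{R/2}$. Then $h-h'\le L|z|\le\Psi(z)$, which is impossible. If $r=1$ or $r'=1$, moving that point outward increases $\Xi$, because $G'(1)=1/10$ and $c$ is small. Both points are therefore interior.

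The first derivative test says that
\[
e_{n+1}-D\Psi+G'(r)X/r\qquad\text{and}\qquad e_{n+1}-D\Psi-G'(r')X'/r'
\]
are normal at $X$ and $X'$, respectively. Their vertical components are at least $4/5$. Thus there is a rotation $O$ taking $\nu(X')$ to $\nu(X)$ with $|O-I|\le C(n)(r^{1-n/2}+r'^{1-n/2})$.

Let $\tau_i$ be an orthonormal eigenbasis of $B=B(X')$, with eigenvalues $\beta_i\ge0$. Differentiate $\Xi$ twice along the pair of geodesics with velocities $(O\tau_i,\tau_i)$, and sum with weights $\beta_i$. The term containing $A(X')$ vanishes. The term containing $A(X)$ is a positive multiple of $\ip{OBO^{-1}}{A(X)}$, which is nonnegative by \eqref{eq:dual}. Using \eqref{eq:G}, we obtain
\[
0\ge\frac1{40}\bigl(r^{-n/2-1/4}+r'^{-n/2-1/4}\bigr)-\frac{C(n)c}s\bigl(r^{2-n}+r'^{2-n}\bigr).
\]
Since $s\ge r^{3/4}$ and $n\ge3$, we have $r^{2-n}/s\le r^{-n/2-1/4}$, and likewise for $r'$. This is a contradiction for small $c$.
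\end{proof}

\begin{proposition}\label{prop:decay}
We have $\omega(t)=O(t^{1-n/2})$.
\end{proposition}

\begin{proof}
For large $t$, take $R=16t$ and $s=R^{3/4}$. Choose $\rho\in[t,2t]$ such that the shell $\bigl||y|-\rho\bigr|<2s$ has energy at most $Cs/t$. Choose $y$ with $|y|=\rho$ and $|Du(y)|=\omega(\rho)$. By \eqref{eq:osc}, $Du$ oscillates by at most $Ct^{-1/(4n)}$ on $\Disc_s(y)$. Apply Lemma~\ref{lem:two} to the segment of length $s$ from $y$ in the direction of $Du(y)$. Since $G(R)\le CR^{1/2}$, we get
\[
\omega(2t)\le\omega(\rho)\le\omega(8t)+Ct^{-1/(4n)}.
\]
Iterating, and using $\omega\to0$, gives $\omega(t)\le Ct^{-1/(4n)}$.

Now fix $\lambda\ge5$, let $|y_0|=t$ be large, and take $R=2\lambda t$. Use Lemma~\ref{lem:two}, in both orders, to compare each point of $\Disc_{t/4}(y_0)$ with $2y_0$. The oscillation of $u$ on this disc is at most $\frac52t\,\omega(\lambda t)+C_\lambda t^{2-n/2}$. By Lemma~\ref{lem:gradient},
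\[
\omega(t)\le C_1\omega(\lambda t)+C_\lambda t^{1-n/2},
\]
where $C_1$ depends only on $n$. Choose $\lambda$ with $\lambda^{1/(4n)}>C_1$. Then $C_1^j\omega(\lambda^jt)\to0$ and $C_1\lambda^{1-n/2}<1$, so a second iteration proves the proposition.
\end{proof}

\subsection{The blow-down}

We next use a monotonicity formula for the Newton tensor; compare Alencar--Silva Neto \cite{AS}.

We also use Savin's small perturbation theorem \cite[Theorem~1.1]{Savin}, in the following form. Let $\mathcal F(Z,p,y)$ be continuous and nondecreasing in $Z$, with $\mathcal F(0,0,y)=0$. Assume that it is $C^2$ and uniformly elliptic for $|Z|,|p|\le\delta$. Then viscosity solutions of $\mathcal F(D^2w,Dw,y)=0$ in $\Disc_1$ with sufficiently small supremum norm are bounded in $C^{2,\beta}(\Disc_{1/2})$ for some $\beta>0$. The constants depend only on $n$, $\delta$, the ellipticity constants and the $C^2$ bound.

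\begin{proof}[Proof of Theorem~\ref{thm:finite}(i)]
First consider an end as in the preceding subsection. By \eqref{eq:div},
\[
\Div(r^{1-n/2}P\nabla r)=r^{-n/2}\mathcal D,\qquad
\mathcal D=(n-1)S-\frac n2P(\nabla r,\nabla r)\ge0.
\]
With $\tau=\nabla r/|\nabla r|$, identity \eqref{eq:squares} gives
\begin{equation}\label{eq:deficit}
\bigl|A-S(\tfrac2ng-\tau\otimes\tau)\bigr|^2\le\tfrac4nS\mathcal D .
\end{equation}
The flux $J(t)=t^{1-n/2}\int_{\{r=t\}}P(\nabla r,\tau)$ is nonnegative and nondecreasing. On $\Omega_t=\{t\le r\le2t\}$, the coarea formula gives
\begin{equation}\label{eq:coarea}
(n-1)\int_{\Omega_t}S=\int_{\Omega_t}\mathcal D+\frac n2\int_t^{2t}J(s)s^{n/2-1}\,ds .
\end{equation}
Now $S$ is the Euclidean divergence of $Du/\sqrt{1+|Du|^2}$, so Proposition~\ref{prop:decay} gives $\int_{\Omega_t}S\le Ct^{n/2}$. Hence $J$ has a finite limit $J_\infty$, and $\int r^{-n/2}\mathcal D<\infty$. If $J_\infty=0$, then $P(\nabla r,\nabla r)$ and $\mathcal D$ both vanish. In that case $S=0$ and $u$ is constant.

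Suppose $J_\infty>0$, and put $u_t(y)=t^{n/2-2}\bigl(u(ty)-u(te_1)\bigr)$. Since $|Du_t|\le C|y|^{1-n/2}$, these functions subconverge locally uniformly on $\R^n\setminus\{0\}$ as $t\to\infty$. By \eqref{eq:deficit} and Cauchy--Schwarz,
\[
t^{-n/2}\int_{\Omega_t}\bigl|A-S(\tfrac2ng-\tau\otimes\tau)\bigr|\longrightarrow0 .
\]
Every limit $v$ thus satisfies $D^2v=(\frac2nI-\hat y\otimes\hat y)\Delta v$ in distributions. Taking the divergence shows that $\mu=\Delta v$ is radial and that $\frac2n\mu'+\mu/|y|=0$. Since $Dv\to0$ at infinity, it follows that $Dv=\alpha|y|^{1-n/2}\hat y$. By \eqref{eq:coarea}, $\alpha$ is a positive dimensional multiple of $J_\infty$. In particular, the limit is unique.

Let $\bar u$ be the Schwarzschild graph with $a^{(n-2)/2}=\alpha$. Its rescalings $\bar u_t$ converge smoothly to $v$. Both $u_t$ and $\bar u_t$ solve
\[
\tr(\gamma D^2w\,\gamma)-|\gamma D^2w\,\gamma|=0,\qquad\gamma=(I+t^{2-n}Dw\otimes Dw)^{-1/2}.
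\]
This operator is nondecreasing in $D^2w$, because $|Z|\le\tr Z$ for $Z\ge0$. Near the derivatives of $v$ it is smooth and uniformly elliptic, uniformly for large $t$. Savin's theorem, applied to $u_t-\bar u_t$, gives $u_t\to v$ in $C^2_{\rm loc}$. This is \eqref{eq:asymp}.

It remains to remove the assumption $H\ge0$. By Proposition~\ref{prop:graph}, an end $Y$ of $M$ is diffeomorphic to $\Sph^{n-1}\times[0,\infty)$ and so is simply connected. The tensor $\widetilde A=\operatorname{sgn}(H)A$ is locally Lipschitz. It satisfies the Gauss equation everywhere and the Codazzi equation almost everywhere. The corresponding Gauss--Weingarten system is integrable, since the mollified connections have curvature tending locally uniformly to zero. We obtain an almost smooth isometric immersion $\widetilde F$ of $Y$ with shape operator $\widetilde A$.

Proposition~\ref{prop:graph} and the argument above apply to $\widetilde F$. Thus, far out on $Y$, either $S\equiv0$ or $S>0$ everywhere. In both cases $\widetilde A=\pm A$ there with a constant sign, so $F$ and $\widetilde F$ are congruent there.
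\end{proof}

\section{Flux and the sharp energy bound}\label{sec:gap}

On an end satisfying \eqref{eq:asymp}, $u$ is eventually increasing along rays. Its distant level sets are closed, strictly convex, and converge in $C^2$ to a round sphere after scaling.

\begin{proof}[Proof of Theorem~\ref{thm:finite}(ii)]
By \eqref{eq:ambient} and \eqref{eq:div}, the vector $\int_\Sigma P\eta\in\R^{n+1}$ is the same for all distant level sets $\Sigma$ of such an end. Let $m$ be the outward horizontal normal of $\Sigma$ and $H_\Sigma=\Div_\Sigma m$. By \eqref{eq:theta},
\[
\eta=\cos\theta\,m+\sin\theta\,e_{n+1},\qquad P\eta=H_\Sigma\sin\theta\,\eta-\nabla^\Sigma\theta .
\]
We have $\int_\Sigma\nabla^\Sigma\theta=\int_\Sigma\theta H_\Sigma m$ and $\theta\sim\alpha|y|^{1-n/2}$. Letting $\Sigma$ tend to infinity gives
\[
\int_\Sigma P\eta=\int_\Sigma H_\Sigma\bigl(\sin^2\theta\,e_{n+1}+(\sin\theta\cos\theta-\theta)m\bigr)
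=(n-1)|\Sph^{n-1}|\alpha^2e_{n+1}.
\]

If $U$ is empty, $F$ covers a hyperplane and is an embedding. Otherwise let $U_0$ be a component of $U$. It is not relatively compact, since integrating \eqref{eq:div} with $f=|X|^2$ would then give $\int_{U_0}S=0$. By (i), outside a compact set $U_0$ is a nonempty union of ends satisfying \eqref{eq:asymp}. Let $\alpha_j$ be their coefficients and $\nu_j$ their limiting normals, oriented so that $H>0$. Integrating \eqref{eq:div} for linear $f$ gives
\begin{equation}\label{eq:balance}
\sum_j\alpha_j^2\nu_j=0 .
\end{equation}
Thus \emph{every component of $U$ contains at least two ends}.
\end{proof}

\begin{lemma}\label{lem:det}
At a point where $A$ has one negative and $n-1$ positive eigenvalues,
\[
|\det A|\le2^{n-1}(n-2)|H|^n .
\]
Equality holds only for eigenvalues $\lambda,\dots,\lambda,-\frac{n-2}2\lambda$.
\end{lemma}

\begin{proof}
Let $s_1=(n-1)\lambda$ and $s_2$ be the first two elementary symmetric functions of the positive eigenvalues. By scalar flatness, the negative eigenvalue is $-s_2/s_1$. Maclaurin's inequality gives $s_2/s_1\le\frac{n-2}2\lambda$, so $H\ge\lambda/2$. By the arithmetic--geometric mean inequality, $|\det A|\le\frac{n-2}2\lambda^n$, with equality only if the positive eigenvalues agree.
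\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(iii)]
We count critical points as in \cite{ZhouMin}. For almost every $v\in\Sph^n$, the function $\ip Xv$ is Morse and $v$ is not a limiting normal of an end. The gradient of $\ip Xv$ is then bounded away from zero outside a compact set. There are finitely many critical points, and the relative Morse inequalities apply.

A sufficiently low sublevel set $L$ is contained in the ends and meets each of them. Use $\mathbb Z_2$ coefficients. The ends are simply connected, so $H_1(L)\to H_1(M)$ is zero. The kernel of $H_0(L)\to H_0(M)$ has dimension at least $k-1$. Thus the number of critical points of index one is at least $\dim H_1(M,L)\ge k-1+b_1$.

Let $M_1$ be the open set where $A$ is invertible and has index one for some choice of $\nu$. This choice is unique, since $n\ge3$. The critical points just counted are the points of $M_1$ with $\nu=v$. The area formula and Lemma~\ref{lem:det} give
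\[
(k-1+b_1)|\Sph^n|\le\int_{M_1}|\det A|\le2^{n-1}(n-2)\int_M|H|^n,
\]
which is the required inequality.

Suppose equality holds and $F$ is not a hyperplane. By (ii), $M_1$ is nonempty, and equality holds on it in Lemma~\ref{lem:det}. By do Carmo--Dajczer \cite[Theorem~4.2]{dCD}, a hypersurface of dimension $n\ge3$ with principal curvatures $\lambda,\dots,\lambda,\mu(\lambda)$, where $\lambda\ne0$ and $\mu\ne\lambda$, is locally rotational. Lemma~\ref{lem:continuation} completes the proof.
\end{proof}

Parts (ii) and (iii) already give the sharp first gap and its equality case.

\section{Global classification of two-ended hypersurfaces}\label{sec:two}

Assume that $M$ is orientable and has finite energy and two ends. By Section~\ref{sec:gap}, $U$ is connected, so there is a global normal with $H\ge0$. By \eqref{eq:balance}, the limiting normals are opposite. We may write the ends as $h=u_+(y)$ and $h=-u_-(y)$, where $u_\pm$ satisfy \eqref{eq:asymp} and $\nu\to\pm e_{n+1}$. On both ends, $\nu$ points into the convex horizontal slices.

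Let $\ell_\pm$ be the limits of $u_\pm$. They are infinite for $n=3,4$ and finite for $n\ge5$. The function $h$ attains neither its supremum nor its infimum. Otherwise an extremal set would be compact, because the ends contain no critical points. A small perturbation $\pm h+\eps|X|^2$ would then have a local maximum, contrary to \eqref{eq:ambient}. Hence $h$ is a proper map from $M$ to the interval $\mathcal I=(-\ell_-,\ell_+)$. Near each endpoint of $\mathcal I$, its level sets are single convex spheres.

\subsection{An immersed solid}

A \emph{filling} over an open set $O\subset\R^{n+1}$ is an $(n+1)$-manifold $W$ with boundary $F^{-1}(O)$, together with a proper immersion $\Phi:W\to O$ that extends $F$ and for which $\nu$ points inward. Constructing fillings by sweeping with hyperplanes goes back to Gromov \cite{Gromov}. You--Zhang \cite{YZ} constructed fillings of closed hypersurfaces under a sign condition on the Newton tensor, and used them to classify closed immersions of constant scalar curvature. We prove the version needed here.

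\begin{proposition}\label{prop:fill}
There is a filling $W$ over $\R^n\times\mathcal I$ on which $h$ is proper. Near the endpoints of $\mathcal I$, its slices are the convex bodies bounded by the slices of $M$.
\end{proposition}

\begin{proof}
\emph{Step 1: perturbation.} Under the normal variation with speed $1+|X|^2$, the derivative of $A$ is
\[
2g+2\ip X\nu A+(1+|X|^2)A^2>0 .
\]
We have $P\ge0$ everywhere and $P>0$ outside a compact set. Cutting off this variation far out therefore gives a nearby inward normal graph with the following property:
\begin{equation}\label{eq:strict}
\text{the trace of $A$ on every tangent $(n-1)$-plane is positive.}
\end{equation}
A further small perturbation makes $h$ a Morse function such that no other sheet passes through the image of a critical point. It suffices to fill this perturbed immersion, since attaching the region between the normal graph and $M$ then fills $F$.

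The convex slices give a filling over $O_c=\R^n\times(-\ell_-,c)$ for $c$ near $-\ell_-$. An increasing union of fillings is a filling, so it has a maximal extension $W$ over some $O_c$. Over each compact interval of heights, $W$ has no points with $|y|$ large: the number of preimages is locally constant off the hypersurface, and is initially zero there. Suppose that $c<\ell_+$.

\emph{Step 2: lifting the inner sides.} Fix $z$ at height $c$. Let $V$ be a small neighborhood of $z$, and let $V_i\subset V$ be the closed inner sides of the finitely many sheets through $z$. A superscript $-$ denotes the part below height $c$. We claim that each $V_i^-$ lifts to $W$, compatibly with its boundary sheet.

Suppose first that $h$ is regular on the sheet. In suitable horizontal coordinates $(y',y_n)$, the inner side is $y_n\ge f(y',h)$. By \eqref{eq:strict}, the nearby slices of this sheet have uniformly positive mean curvature toward the inner side. At a fixed height slightly below $c$, move from the sheet into $W$ in direction $e_n$. Let $\ell(y')\in(0,\infty]$ be the first time of return to $\partial W$. This function is lower semicontinuous.

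Fix a small $\rho>0$, and suppose $\ell(y_0')=\delta$. The function $\ell(y')+\delta|y'-y_0'|^2/\rho^2$ attains its minimum $\ell_0$ over $\{|y'-y_0'|\le\rho\}$ at an interior point. Near that point, the horizontal $(n-1)$-manifold
\[
\Gamma:\quad y_n=f+\ell_0-\delta|y'-y_0'|^2/\rho^2
\]
lifts to $W$ and touches $\partial W$. Let $m$ be its horizontal unit normal with $\ip m{e_n}>0$. If $\delta$ is small, the mean curvature vector $\vec H_\Gamma$, taken as a trace, is a positive multiple of $m$. At the contact point $\ip\nu m\le0$, because the ray arrives from inside $W$. The second derivative test gives
\[
\tr_{T\Gamma}A\le\ip{\vec H_\Gamma}\nu\le0,
\]
contrary to \eqref{eq:strict}. Thus $\ell$ has a uniform positive lower bound, and the rays provide the lift when $V$ is small.

Now suppose $z$ is the image of a critical point. There is only one sheet, say $h=f(y)$. Take $V$ to be a cylinder over a Morse ball for $f$, tall enough to contain the graph. If $\nu$ points up, the upward vertical rays cannot meet the boundary again in $V$, and they lift $V_i^-$. If $\nu$ points down, $\Phi$ is a trivial covering over the contractible set $V\cap\{h<\min(f,c)\}$. By \eqref{eq:strict}, the critical point of $f$ has index at least two, so $\{f<c\}$ is connected. The inner collar of this part of the boundary therefore lies in one sheet of the covering. That sheet gives the lift.

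\emph{Step 3: extension.} The lifts are disjoint, and each is open and closed in $\Phi^{-1}(V^-)$. The remainder has no boundary, so it is a finite trivial covering of $V^-$. Thus, over $V^-$, $W$ is the restriction of a model filling over $V$: the disjoint union of the $V_i$ and finitely many copies of $V$.

The model is empty outside a compact part of the level $h=c$. Cover that part by finitely many sets $V$, putting each critical image in only one of them. Any other point of a model at height $c$ has small neighborhoods whose parts below $c$ are nonempty and connected. Hence the identifications between models supplied by $W$ extend uniquely across height $c$. By uniqueness they remain compatible on triple overlaps, after shrinking the cover and the height interval. Gluing gives a filling over some $O_{c+\delta}$, contradicting maximality.

So $c=\ell_+$. Near the top, the number of preimages is zero outside the convex slice and increases by one across it. This gives the last assertion.
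\end{proof}

Give $W$ the flat metric induced by $\Phi$, and attach an outer normal collar to obtain an open flat manifold $\widehat W$. The signed distance $d$ to $M=\partial W$, positive in $W$, is smooth near $M$.

\subsection{Moving planes}

We adapt the reflection method used in \cite{Schoen,HL}. An auxiliary function, as in Chen--Li \cite{CL}, replaces finer expansions at infinity. A narrow-region argument, as in Berestycki--Nirenberg \cite{BN}, replaces the Hopf lemma at degenerate points.

Choose any horizontal direction as $e_1$, and put $x_1=\ip X{e_1}$. Let $y^t$ be the reflection of $y$ in $\{y_1=t\}$. Let $u$ be either of $u_\pm$, extended by a constant inside one of its distant level sets, and put
\[
v_t(y)=u(y)-u(y^t).
\]
Fix a large $t_0$, so that $\ip\nu{e_1}>0$ on the ends at $y=-t_0e_1$. This number and the radii $R_1,R_2$ below are independent of the direction $e_1$.

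\begin{lemma}\label{lem:far}
There is $R_1$ with the following property. If $t\ge-t_0$, $R\ge R_1$, and $v_t\ge0$ on $\{y_1\ge t,\ |y|=R\}$, then $v_t\ge0$ on $\{y_1\ge t,\ |y|\ge R\}$.
\end{lemma}

\begin{proof}
Put $\gamma(p)=(I+p\otimes p)^{-1/2}$. In an orthonormal frame, $A$ is a positive multiple of $\gamma(Du)D^2u\,\gamma(Du)$. Write $B$ in that frame and set $a=\gamma(Du)B\gamma(Du)$. Then $\ip a{D^2u}=0$, and \eqref{eq:asymp} gives $a=a_0+o(1)$, where $a_0=\frac{n-2}nI+\hat y\otimes\hat y$. Apply \eqref{eq:dual} to the reflected graph, and use the Lipschitz continuity of $\gamma$. For large $|y|$ with $|y^t|\ge|y|/2$, we obtain
\begin{equation}\label{eq:linear}
\ip a{D^2v_t}\le C|D^2u(y^t)|\,|Dv_t|\le C|y|^{-3/2}|Dv_t| .
\end{equation}
By \eqref{eq:asymp}, the condition $|y^t|\ge|y|/2$ holds whenever $|y|$ is large and $v_t(y)<0$.

Let $\varphi>0$ be the first Dirichlet eigenfunction of the cap in $\Sph^{n-1}$ centered at $e_1$ whose first eigenvalue is $\frac34(n-1)$. This cap is larger than a hemisphere. So $\phi=|y|^{3/4}\varphi(\hat y)$ is comparable to $|y|^{3/4}$ on $\{y_1\ge-t_0,\ |y|\ge R_1\}$ for large $R_1$. A computation in polar coordinates gives
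\[
\ip{a_0}{D^2\phi}=-\frac{3(n-1)}{8n}|y|^{-2}\phi .
\]
Since $v_t=O(|y|^{1/2})$, the quotient $v_t/\phi$ tends to zero at infinity. If the lemma fails, this quotient has a negative interior minimum $-\eps$. There the left side of \eqref{eq:linear} is at least $C^{-1}\eps|y|^{-5/4}$, and the right side is at most $C\eps|y|^{-7/4}$. This is impossible for large $R_1$.
\end{proof}

For $x\in M$ with $x_1\ge t$, consider the straight segment in $\widehat W$ that starts at $x$, has direction $-e_1$, and has length $2(x_1-t)$. When it exists, denote its endpoint by $\sigma_t(x)$. Then $\Phi\circ\sigma_t$ is the reflection of $F$.

Suppose $\sigma_t(x)$ is near $M$, with nearest point $x_*$, and put $w=d\circ\sigma_t$. Let $\Pi:T_xM\to T_{x_*}M$ be reflection followed by orthogonal projection. On compact sets,
\begin{equation}\label{eq:w}
\cL w\le-qw+C(w^2+|\nabla w|^2),\qquad q=|A(x_*)\Pi B^{1/2}|^2 .
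\end{equation}
To see this, write $A_*=A(x_*)$. The Hessian of $d$ is $-A_*(I-dA_*)^{-1}$ on $T_{x_*}M$ and vanishes in the normal direction. By \eqref{eq:ambient},
\[
\cL w=-\ip B{\Pi^*A_*\Pi}-qw+O(w^2).
\]
Since $\Pi^*\Pi=I-\nabla w\otimes\nabla w$, the map $\Pi$ differs from an isometry by $O(|\nabla w|^2)$. Now \eqref{eq:dual} gives \eqref{eq:w}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}(iv)]
Call $t$ \emph{good} if all the segments defining $\sigma_t$ exist and lie in $W$. For a point far out on an end, this condition is equivalent to $v_t(y)\ge0$, by convexity of the slices. By Lemma~\ref{lem:far}, with $R_1$ large, every $t>R_1$ is good. Since the slices of $W$ are compact, the good values form a closed half-line. If $t$ is good, then
\begin{equation}\label{eq:sign}
\ip\nu{e_1}\le0\qquad\text{on }\{x_1>t\}.
\end{equation}
Hence the least good value, denoted by $t$ from now on, lies in $[-t_0,R_1]$.

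Fix $R_2\gg R_1+t_0$, and let $M'$ be the compact set $\{x\in M:|y|\le R_2\}$. We claim that $v_t\equiv0$ on $\{y_1>t,\ |y|>R_2-1\}$ for one of the two ends. Suppose not. Apply the strong maximum principle and the Hopf lemma to \eqref{eq:linear}. On both ends, $v_t>0$ in this region, and $\partial_1u>0$ on $\{y_1=t,\ |y|=R_2\}$. For $t'<t$ close to $t$, we thus have $v_{t'}\ge0$ on $\{y_1\ge t',\ |y|=R_2\}$. By Lemma~\ref{lem:far}, all segments for $t'$ starting in $\{|y|\ge R_2\}$ lie in $W$.

\emph{Step 1: there is no interior contact.} The set $Z=\{x:x_1>t,\ \sigma_t(x)\in M\}$ lies in $M'$. Suppose it is nonempty. For small $\delta>0$, the function $f=x_1+\delta|X|^2$ attains its maximum $f_0$ over $\overline Z$ only in $\{x_1>t\}$. Choose a compact neighborhood of this maximum set, contained in $\{x_1>t\}$, on which $w\ge0$ is smooth. Minimize $w-\eps(f-f_0)$ there.

At a minimizer, $0\le w\le\eps(f-f_0)$. As $\eps\downarrow0$, the minimizers therefore approach the maximum set, and are interior. At these points $w=o(\eps)$ and $|\nabla w|=O(\eps)$, whereas $\cL w\ge2(n-1)\delta\eps$. This contradicts \eqref{eq:w}.

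\emph{Step 2: the plane can move further.} For $t'<t$ close to $t$, compactness shows that $\sigma_{t'}$ is defined on $M'\cap\{x_1\ge t'\}$, with values in $\widehat W$. Now let $w=d\circ\sigma_{t'}$. Suppose that $\{w<0\}$ is nonempty for a sequence $t'\uparrow t$. These sets avoid $\partial M'$ and $\{x_1=t'\}$. By Step 1, they accumulate only on $\{x_1=t\}$. Put
\[
K=2+\max_{M'}|X|^2,\qquad K'=5K\max_{M'}S^2,\qquad f=K-|X|^2-K'(x_1-t)^2 .
\]
Then $1\le f\le K$ on $\{w<0\}$ for $t'$ near $t$. The quotient $w/f$ has an interior minimum $-\eps$ there, and $\eps\to0$. At this minimum, $\nabla w=-\eps\nabla f$ and $\cL w\ge-\eps\cL f$. By \eqref{eq:w},
\[
2(n-1)+2K'B(\nabla x_1,\nabla x_1)\le Kq+O(\eps).
\]
Pass to a subsequence along which the points and the tensors $N$ converge. At the limit point, $x_1=t$, $x_*=x$ and $A=SN$, and
\begin{equation}\label{eq:limit}
2(n-1)+2K'B(\nabla x_1,\nabla x_1)\le Kq .
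\end{equation}
The limit of $\nabla w$ is $-2\ip\nu{e_1}\nabla x_1$, and it vanishes. There are three cases.

If $\nu=-e_1$, the short segments starting nearby enter $W$, contradicting $w<0$.

If $\nu=e_1$, then \eqref{eq:sign} shows that the point is a local maximum of $x_1$. Thus $A\le0$. Since $\tr A=|A|$, we get $A=0$ and $q=0$, contradicting \eqref{eq:limit}.

If $e_1$ is tangent, then $\Pi$ is the reflection $I-2e_1\otimes e_1$. Put $\beta=B(e_1,e_1)$. By \eqref{eq:squares}, $|N-e_1\otimes e_1|=\sqrt{2\beta}$ and $B\le2g$. Hence
\[
q=S^2|N\Pi B^{1/2}|^2\le S^2\bigl(\sqrt\beta+2\sqrt\beta\bigr)^2=9S^2\beta .
\]
This gives $Kq\le2K'\beta$, again contradicting \eqref{eq:limit}.

Thus $\sigma_{t'}$ takes values in $W$ for all $t'$ slightly less than $t$. Each point of a segment for $t'$ is the endpoint of a segment for some $t''\ge t'$. These values $t'$ are therefore good, contrary to the choice of $t$. The claim follows.

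\emph{Step 3: rotational symmetry.} For every horizontal direction, one of the two ends has all its level sets beyond a fixed radius symmetric in a common hyperplane normal to that direction. The two resulting sets of directions are closed and cover $\Sph^{n-1}$, so one of them has interior. On the corresponding end, every symmetry hyperplane contains the centroid of each of these level sets. The centroids therefore have a common horizontal projection. Reflections in an open set of directions generate $O(n)$, so this end is rotational. Lemma~\ref{lem:continuation} applies.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Suppose $F$ is neither a hyperplane nor a Schwarzschild hypersurface. Theorem~\ref{thm:finite}(ii) gives $k\ge2$. The inequality in (iii) is strict, so $k-1+b_1<2$. Thus $k=2$ and $H_1(M;\mathbb Z_2)=0$. In particular $M$ is orientable, and (iv) gives a contradiction.
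\end{proof}

\section{Testing the energy assumption}\label{sec:example}

The following hypersurfaces are scalar-flat analogues of the minimal $k$-noids of Jorge--Meeks \cite{JM}.

\begin{example}\label{ex:noids}
For each $k\ge3$, there is a complete, properly immersed scalar-flat hypersurface in $\R^4$ with finite energy and $k$ ends.
\end{example}

\begin{proof}[Verification]
We construct its support function. Write points of $\Sph^3\subset\mathbb C^2$ as $(z,z')$, with $z=se^{i\phi}$, and let $\mathcal C$ be the circle $z=0$. For $1<\mu\le2$, let $Y_\mu$ be the quotient of the universal cover of $\Sph^3\setminus\mathcal C$ in which $\phi$ has period $2\pi/\mu$. Let $o$ be the point $s=1$, $\phi=0$, and let $\vartheta$ be the distance from $o$.

Consider functions that are even in $\phi$ and invariant under rotations of $z'$. By separation of variables, the Friedrichs extension of $-\Delta$ on these functions has eigenvalues $l(l+2)$, where $l=j\mu+2i$ and $i,j\ge0$ are integers. None equals $3$. So there is a unique such solution of
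\[
(\Delta+3)p=-4\pi\delta_o
\]
with finite Dirichlet integral near $\mathcal C$. Near $o$ it differs from $\cos2\vartheta/\sin\vartheta$ by a smooth function. Subtracting a cutoff of this singular term and rescaling $\phi$ shows that $p$ depends continuously on $\mu$.

Near $\mathcal C$,
\begin{equation}\label{eq:series}
p=\sum_{j\ge0}c_js^{j\mu}f_{j\mu}(s^2)\cos j\mu\phi,\qquad
f_m={}_2F_1\bigl(\tfrac{m-1}2,\tfrac{m+3}2;m+1;\,\cdot\,\bigr).
\end{equation}
Every $c_j$ is nonzero, since no cosine mode of $\delta_o$ vanishes. For $m>1$, the power series gives $f_m\ge1$ on $[0,1)$ and $|f_m(x)|\le(1-|x|)^{-m/2}$ for complex $|x|<1$. Evaluating the modes at $s=1/2$ gives $|c_j|\le C2^{j\mu}$. Thus \eqref{eq:series} converges geometrically for small $s$, locally uniformly in $\mu$.

The tensor $Q=\nabla^2p+pg$ is trace-free and Codazzi. We claim that it is invertible on $Y_\mu\setminus\{o\}$. For $\mu=2$, we have $p=\cos2\vartheta/\sin\vartheta$. In this case $Q$ has eigenvalues $(2,-1,-1)/\sin^3\vartheta$, and $c_0=-1$, $c_1=3/4$. For general $\mu$, the same eigenvalues describe $Q$ near $o$ up to a bounded error. Near $\mathcal C$, by \eqref{eq:series}, the eigenvalues are
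\[
c_0+o(1),\qquad-\frac{c_0}2\pm\mu(\mu-1)c_1s^{\mu-2}+o(1).
\]
So $|\det Q|$ is bounded below near $o$ and $\mathcal C$, locally uniformly in $\mu\in(1,2]$. Near $\mu=2$ this uses $s^{\mu-2}\ge1$. The set of $\mu$ for which the claim holds is therefore open.

Closedness follows from a spherical version of the Lewy--Gleason--Wolff inequality \cite{GW}. Where $Q$ is invertible, the eigenvalues $\kappa_i$ of $Q^{-1}$ satisfy $\sigma_2(\kappa)=0$. Also $\Delta Q=3Q$, and $\nabla Q$ is symmetric and trace-free. In an eigenframe,
\[
\Delta\log|\det Q|=9-\sum_{i,j,l}\kappa_i\kappa_jQ_{ijl}^2
=9-\sum_i\Bigl(\sum_{j\ne i}(\kappa_i+\kappa_j)Q_{ijj}\Bigr)^2\le9 .
\]
Outside fixed small neighborhoods of $o$ and $\mathcal C$, the minimum principle gives a positive lower bound for $|\det Q|$ that persists under limits in $\mu$. This proves the claim for all $\mu\in(1,2]$.

Now take $\mu=k/(k-1)$. Then $p$ lifts to the $(k-1)$-fold cyclic cover of $\Sph^3$ branched along $\mathcal C$, where it has $k$ poles. Remove the poles, let $\xi$ be the projection to $\Sph^3$, and define $F=\nabla p+p\,\xi$. Away from $\mathcal C$ we have $dF=Q$. So $F$ is an immersion with normal $\xi$ and principal curvatures $-\kappa_i$, and it is scalar-flat.

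Near $\mathcal C$, use the coordinates $\zeta$ and $\psi=\arg z'$, where $\zeta^{k-1}=z$. The map $F$ is the Euclidean gradient of the homogeneous extension of $p$ of degree one. Since $z^{j\mu}=\zeta^{jk}$ and $z^{j\mu-1}=\zeta^{(j-1)k+1}$ for $j\ge1$, the series \eqref{eq:series} shows that $F$ is real analytic across $\zeta=0$, with
\[
F=(\mu c_1\bar\zeta,\ c_0e^{i\psi})+O(|\zeta|^2).
\]
Thus $F$ is an immersion there too. Near each pole, $|F|\sim\vartheta^{-2}$ and $|H|^3|\det Q|$ is bounded. Hence $F$ is proper and complete, has $k$ ends, and has finite energy.
\end{proof}

\section{Further questions}\label{sec:questions}

By Theorem~\ref{thm:main}, the only energies in $[0,2E_n]$ are $0$ and $E_n$. Do three-ended immersions have energies approaching $2E_n$? This would make the second gap sharp. We have not proved it even for $n=3$, and the construction in Example~\ref{ex:noids} relies on the linearity of the support function equation in that dimension. We also do not know whether orientability can be omitted from Theorem~\ref{thm:finite}(iv).

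\end{document}
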